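\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\K}[1]{\overleftrightarrow{K}_{\!#1}}

\title{Complete butterfly-minors in highly connected digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that for every $t$ there is an integer $d$ such that every strongly $t$-connected digraph with all in- and out-degrees at least $d$ contains the complete digraph on $t$ vertices as a butterfly-minor. The connectivity $t$ is best possible up to an additive constant of two.

As a consequence, every digraph is a butterfly-minor of every digraph of sufficiently large strong connectivity. This is the analogue for butterfly-minors of Mader's theorem that highly connected graphs have large complete minors.

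\smallskip
\noindent\textbf{Keywords.} strong connectivity, butterfly-minor, complete digraph, unavoidable minors
\end{abstract}

\section{Introduction}

Which minors does connectivity force? For undirected graphs the answer is classical. Every $2$-connected graph has a $K_3$-minor, every $3$-connected graph has a $K_4$-minor, and these two graphs are the starting points of the generation theorems for the two classes. Mader \cite{Mader67} showed that the pattern continues: for every $t$, every graph of sufficiently large connectivity has a $K_t$-minor. In fact, large minimum degree is enough.

For digraphs and butterfly-minors, the first level is well understood. Wiederrecht \cite{Wie20} showed that every strongly $2$-connected digraph contains, as a butterfly-minor, a bidirected cycle or one exceptional digraph on four vertices. Hatzel, Kreutzer, Protopapas, Reich, Stamoulis, and Wiederrecht \cite{HKPRSW} generated all strongly $2$-connected digraphs from this base class. Every strongly $3$-connected digraph contains a bidirected cycle of odd length as a butterfly-minor \cite{ST87,Tho92}.

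Neither of the two standard routes to complete minors is available beyond this point. Degrees do not suffice, because Thomassen \cite{Tho85} constructed digraphs of arbitrarily large minimum out-degree without even directed cycles. Linkages are not available either, because no amount of strong connectivity makes a digraph $2$-linked \cite{Tho91}. Whether large strong connectivity forces a subdivision of every fixed digraph is an open problem, recorded by Aboulker, Cohen, Havet, Lochet, Moura, and Thomass\'e \cite{ACHLMT} in their study of Mader's conjecture on transitive tournaments \cite{Mader85}. To our knowledge, the corresponding question for butterfly-minors has been open as well.

\subsection{Our result: every digraph is unavoidable}

We answer the question for butterfly-minors. Let $\K{t}$ be the digraph on $t$ vertices with both edges between every two of them. The \emph{minimum semi-degree} of a digraph is the least in- or out-degree of any of its vertices.

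\begin{theorem}\label{thm:main}
For every $t\ge 2$ there is an integer $d(t)=t^{O(t^9)}$ such that every strongly $t$-connected digraph of minimum semi-degree at least $d(t)$ contains $\K{t}$ as a butterfly-minor.
\end{theorem}

A strongly $k$-connected digraph has minimum semi-degree at least $k$, and every digraph on at most $t$ vertices is a subgraph of $\K{t}$. So we obtain the following.

\begin{corollary}\label{cor:main}
For every digraph $H$ there is an integer $k$ such that every strongly $k$-connected digraph contains $H$ as a butterfly-minor. Equivalently, the members of any proper butterfly-minor-closed class have bounded strong connectivity.
\end{corollary}

The connectivity in Theorem~\ref{thm:main} can hardly be lowered, however large the degrees are.

\begin{proposition}\label{prop:sharp}
For all $t\ge4$ and $d\ge1$ there is a strongly $(t-3)$-connected digraph of minimum semi-degree at least $d$ that does not contain $\K{t}$ as a butterfly-minor.
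\end{proposition}

Our proof does not produce subdivisions, and we do not settle the problem for subdivisions. We make no attempt to optimise $d(t)$.

\subsection{Earlier work}

Large strong connectivity implies large directed treewidth. By the directed grid theorem of Kawarabayashi and Kreutzer \cite{KK15}, it therefore forces a large cylindrical grid as a butterfly-minor; a polynomial bound was announced in \cite{CILNS}. This yields only planar digraphs. Directed flat wall theorems, see \cite{HKKW} and the references there, describe digraphs without large complete butterfly-minors locally, near a wall.

Complete digraphs have been found under other hypotheses. K\"uhn, Osthus, and Young \cite{KOY} showed that minimum out-degree of order $\sqrt{t}\,n^{3/4}$ forces a subdivision of $\K{t}$ in a digraph on $n$ vertices. For tournaments, minimum out-degree $O(t^2)$ is enough \cite{GPS}. Large dichromatic number also forces a subdivision of $\K{t}$ \cite{ACHLMT}.

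Three ideas in our proof come from elsewhere. Passing to a smallest set with small boundary, and uncrossing it with other such sets, is the method of atoms \cite{Ham77}. Building a minor from short paths that survive the deletion of small sets follows Plotkin, Rao, and Smith \cite{PRS}. Certifying that a vertex is well connected by reserving a large ball around it follows Koml\'os and Szemer\'edi \cite{KS96}. The only external results used in the proof of Theorem~\ref{thm:main} are Menger's theorem and the description of butterfly-minors by models.

\section{Preliminaries}

Digraphs have no loops or parallel edges. They are finite, except for two auxiliary digraphs defined in Section~\ref{sec:zones}. Paths and cycles are directed, and we identify a subgraph with its vertex set when no confusion arises. We write $[t]=\{1,\dots,t\}$.

For a vertex set $X$ of a digraph $D$, let $N^+(X)$ be the set of vertices outside $X$ with an in-neighbour in $X$, and define $N^-(X)$ symmetrically. The digraph $D$ is \emph{strongly $t$-connected} if it has more than $t$ vertices and $D-C$ is strongly connected whenever $|C|<t$. In that case $|N^+(X)|\ge t$ for every non-empty $X$ with $X\cup N^+(X)\ne V(D)$, and likewise for $N^-$.

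\paragraph{Trees and balls.}
An \emph{out-tree} (\emph{in-tree}) is a rooted tree with all edges directed away from (towards) the root. Its \emph{depth} is the greatest length of a path in it. The \emph{ball} $B_G(v,r)$ is the set of vertices reachable from $v$ in $G$ by a path of length at most $r$. It is empty if $v\notin V(G)$. If $|B_G(v,r)|\ge m$, then $G$ contains an out-tree with root $v$, exactly $m$ vertices, and depth at most $r$.

\paragraph{Butterfly-minor models.}
A \emph{model} of $H$ in $D$ assigns disjoint \emph{branch sets} to the vertices of $H$. Each branch set is the union of an in-tree and an out-tree that share exactly their root. For every edge $(u,v)$ of $H$, the digraph $D$ must have an edge from the out-tree of $u$ to the in-tree of $v$. The digraph $H$ is a butterfly-minor of $D$ if and only if it has a model in $D$ \cite{AKKW}. Note that $D$ contains $\K{t}$ as a butterfly-minor if and only if its reverse does.

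\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
By \cite{Tho85} there is a digraph $G_1$ of minimum out-degree at least $d$ with no even cycle. Add a disjoint reversed copy $G_2$ of $G_1$, and all edges from $G_2$ to $G_1$. The resulting digraph $G$ has minimum semi-degree at least $d$ and no even cycle. Add $t-3$ vertices, each joined in both directions to all other vertices. This gives a strongly $(t-3)$-connected digraph.

A model of $\K{t}$ in it would contain a model of $\K{3}$ in $G$. The five cycles of $\K{3}$ would then give five cycles of $G$, formed by the six paths between the three roots. Each of these paths is used exactly twice. So the five lengths have an even sum, and one of them is even, a contradiction.
\end{proof}

\section{The expansion theorem}\label{sec:zones}

From now on we fix $t\ge2$ and a strongly $t$-connected digraph $D$ that does \emph{not} contain $\K{t}$ as a butterfly-minor. We set
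\[
c=6t^4,\qquad \gamma=15c(t+1),\qquad \nu=c\gamma+2 .
\]

\paragraph{Zones.}
A \emph{zone} is a pair $(R,Z)$ of disjoint subsets of $V(D)$ such that $N^+(R)\subseteq Z$ or $N^-(R)\subseteq Z$.

Given a zone, we define a digraph $D^+$. Start with $D[R]$. Add the vertices of $N^+(R)\setminus Z$, which we call \emph{exits}, and the edges from $R$ to them. Then give every exit infinitely many new private out-neighbours, which we call \emph{dummies}. The digraph $D^-$ is obtained by applying the same construction to the reverse of $D$.

At least one of $D^+$ and $D^-$ has no exits. In both, a vertex with an out-neighbour that is not a dummy lies in $R$. The dummies let us treat a path that leaves $R$ as if it had reached a very large set.

\begin{definition}
A zone $(R,Z)$ is \emph{$h$-expanding} if $|Z|\le h$, $|R|\ge h^\nu$, and the following holds for each $G\in\{D^+,D^-\}$, each integer $s$ with $h\le s\le h^\gamma$, and each set $S$ with $|S|\le s$: all but at most $s^c$ vertices $y\in R$ satisfy
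\[
|B_{G-S}(y,\sqrt h)|\ge h^\nu .
\]
\end{definition}

This notion is invariant under reversing $D$. Our main technical result says that expansion at one scale implies expansion at a larger scale.

\begin{theorem}\label{thm:step}
There is an integer $h_0=t^{O(1)}$, depending only on $t$, such that for every integer $h\ge h_0$ the following holds. If $D$ has an $h$-expanding zone, then it has an $h^\nu$-expanding zone.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d(t)=2h_0^\nu$, and suppose that $D$ has minimum semi-degree at least $d(t)$. If $|S|\le h_0^\gamma$, then every vertex outside $S$ has at least $h_0^\nu$ out-neighbours and at least $h_0^\nu$ in-neighbours outside $S$. Hence $(V(D),\emptyset)$ is $h_0$-expanding. By Theorem~\ref{thm:step}, $D$ has $h$-expanding zones for arbitrarily large $h$. This is impossible, because $D$ is finite.
\end{proof}

This is the only place where the degrees are used.

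\subsection{Parameters}

For the rest of the paper we fix an $h$-expanding zone $(R_0,Z_0)$, with auxiliary digraphs $D_0^+$ and $D_0^-$. We set
\begin{gather*}
g=\lfloor\sqrt h\rfloor+1,\qquad \mu=h^4,\qquad L=h^{14c},\qquad \ell=\mu L,\qquad w=\ell h^5,\\
x=h^{c\gamma},\qquad H=h^\nu=h^2x,\qquad N=H^{4\nu}.
\end{gather*}
These are listed in increasing order. We choose $h_0$ so that every $h\ge h_0$ satisfies
\begin{equation}\label{eq:large}
h\ge 20t^2\qquad\text{and}\qquad (\lceil 4t\ln N\rceil+2)\,g\le h-1 .
\end{equation}
Since $\ln N=4\nu^2\ln h$, we can take $h_0$ to be polynomial in $t$.

\subsection{Outline of the proof}

The minor we aim for has two halves. The first is a \emph{crossbar}: $t$ out-trees and $t$ in-trees, with an edge from each out-tree to each in-tree. The second is a linkage from the roots of the in-trees back to the roots of the out-trees. The way this linkage pairs the roots is irrelevant, so Menger's theorem applies. The difficulty is that the crossbar may be much larger than the connectivity of $D$, and may block its own return linkage.

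In Section~\ref{sec:refine} we shrink the zone so that deleting a small set inside it cannot separate two large trees. In Section~\ref{sec:wings} we deduce that no small crossbar can have large trees, called \emph{wings}, attached to its roots.

We then show that such a crossbar appears whenever expansion fails at the next scale. There are two ways in which it can fail. Balls may stop growing although only few vertices have been deleted. Then many vertices reach almost the same set, which gives a crossbar (Section~\ref{sec:stall}). Alternatively, a larger set $S$ may trap many vertices. Then we grow $t$ in-trees one after another. Each is stopped just before it blocks many of the trapped vertices, and these vertices can then both reach it and get around it (Section~\ref{sec:traps}).

\section{Refining a zone}\label{sec:refine}

\begin{lemma}\label{lem:zone}
There is a zone $(R,Z)$ with $|Z|\le H$ and $|R|>x$ whose auxiliary digraphs $D^+$ and $D^-$ have the following properties.
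\begin{enumerate}
\item[\textup{(Z1)}] If $G\in\{D^+,D^-\}$ and $|S|\le h^\gamma/2$, then all but at most $x$ vertices $y\in R$ satisfy $|B_{G-S}(y,g)|\ge H$.
\item[\textup{(Z2)}] Let $I\subseteq R$ and $C\subseteq V(D)$ with $|I|\le\mu-t$ and $|C|<t$. Let $T^+\subseteq D^+$ and $T^-\subseteq D^-$ be out-trees, each with at least $L$ vertices and each disjoint from $I\cup C$. Then $D-(I\cup C)$ has a path from the root of $T^+$ to the root of $T^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A\subseteq R_0$ be a smallest set with $|A|\ge L$ such that $|N^+(A)|\le\mu$ or $|N^-(A)|\le\mu$. It exists because $R_0$ is such a set. The lemma is invariant under reversing $D$, so we may assume that $Q=N^+(A)$ has at most $\mu$ vertices.

\paragraph{Step 1: protecting $Q$.}
For a set $P\subseteq A$, give the vertices of $P$ weight $1$ and all other vertices weight $\mu$. Let $f_P(X)$ be the total weight of $N^+(X)$. The function $f_P$ is submodular. For $q\in Q$, call $X$ a \emph{$(P,q)$-set} if $|X\cap P|\ge L$ and $q\notin X\cup N^+(X)$. Let $\lambda_P(q)$ be the minimum of $f_P$ over all $(P,q)$-sets, or $\infty$ if there are none. Shrinking $P$ never decreases $\lambda_P(q)$.

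Start with $P=A$. As long as some $q\in Q$ has $\lambda:=\lambda_P(q)<t\mu$, choose a $(P,q)$-set $X$ with $f_P(X)=\lambda$ and, subject to this, with $|X\cap P|$ minimum. Replace $P$ by $P'=X\cap P$.

We claim that $\lambda_{P'}(q)>\lambda$. Suppose that $X'$ is a $(P',q)$-set with $f_{P'}(X')\le\lambda$. Then $\lambda\le f_P(X')\le f_{P'}(X')\le\lambda$. Hence $N^+(X')$ avoids $P\setminus P'$. Both $X\cap X'$ and $X\cup X'$ are $(P,q)$-sets, so submodularity gives $f_P(X\cap X')=\lambda$. By the choice of $X$ we get $P'\subseteq X'$. Thus $N^+(X')$ avoids all of $P$. It has at least $t$ vertices, so $f_P(X')\ge t\mu>\lambda$. This contradiction proves the claim.

So each $q$ is treated at most $t\mu$ times, and each replacement adds fewer than $t\mu$ vertices to $N^+(P)$. We end with a set $R'\subseteq A$ such that $|R'|\ge L$,
\[
|N^+(R')|\le\mu+t^2\mu^3\le h^{13},\qquad\text{and}\qquad \lambda_{R'}(q)\ge t\mu\quad\text{for all }q\in Q .
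\]
Apply the expansion of $(R_0,Z_0)$ to the set $N^+(R')$, with $s=h^{13}$. Since $L>s^c$, some vertex of $R'$ has a ball with at least $H$ vertices in $D_0^+-N^+(R')$. This ball lies in $R'$, so $|R'|\ge H$.

\paragraph{Step 2: the set $Z$.}
Let $q\in N^+(R')$. For every $C\subseteq V(D)\setminus\{q\}$ with $|C|<t$, fix an in-tree $T(q,C)\subseteq D-C$ with root $q$ and exactly $L$ vertices. It exists because $D-C$ is strongly connected and $|V(D)|\ge H$.

Let $\mathcal C_q$ be the smallest family that contains $\emptyset$ and contains $C\cup\{v\}$ whenever $C\in\mathcal C_q$, $|C|<t-1$, and $v\in T(q,C)\setminus\{q\}$. Then $|\mathcal C_q|\le2L^{t-1}$. Let $Z$ be the union of the trees $T(q,C)$ over all $q\in N^+(R')$ and $C\in\mathcal C_q$. It has the following property.
\begin{quote}
$(\ast)$ If $q\in N^+(R')$, $q\notin C$, and $|C|<t$, then $D[Z]-C$ contains an in-tree with root $q$ and $L$ vertices.
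\end{quote}
Indeed, if $C'\in\mathcal C_q$ is maximal subject to $C'\subseteq C$, then $T(q,C')$ avoids $C$.

Put $R=R'\setminus Z$. Then $N^+(R)\subseteq Z$, so $(R,Z)$ is a zone and $D^+=D[R]$. Moreover $|Z|\le 2h^{13}L^t\le L^{t+1}\le h^\gamma/2$, and $|R|\ge H-|Z|>x$.

\paragraph{Step 3: property (Z1).}
Let $G_0\in\{D_0^+,D_0^-\}$ have the same sign as $G$. Apply the expansion of $(R_0,Z_0)$ to $S\cup Z$, with $s=h^\gamma$. For all but at most $x$ vertices $y\in R$, the ball of radius $\sqrt h$ around $y$ in $G_0-(S\cup Z)$ has at least $H$ vertices. If this ball lies in $R$, then it is contained in $B_{G-S}(y,g)$. Otherwise $y$ reaches an exit of $G$ by a path of length at most $\sqrt h$ in $G-S$, and then $B_{G-S}(y,g)$ is infinite.

\paragraph{Step 4: property (Z2).}
Suppose that (Z2) fails. Let $X$ be the set of vertices reachable from the root of $T^+$ in $D-(I\cup C)$, and put $W=V(D)\setminus(X\cup N^+(X))$. Then $N^+(X)\subseteq I\cup C$ and $T^+\subseteq X\cap R'$. Every vertex of $T^-$ that is not a dummy lies in $W$.

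We first note that for $P\in\{A,R'\}$,
\begin{equation}\label{eq:inside}
W\cap N^+(P)=\emptyset\quad\Longrightarrow\quad W\subseteq P .
\end{equation}
Indeed, in this case no edge enters $W\setminus P$ from $P$ or from $X$. So $N^-(W\setminus P)\subseteq N^+(X)\setminus P\subseteq C$. As $X\ne\emptyset$ and $|C|<t$, the set $W\setminus P$ must be empty.

We have $f_{R'}(X)\le(\mu-t)+(t-1)\mu<t\mu$. Hence $W\cap Q=\emptyset$ by Step~1, and $W\subseteq A$ by \eqref{eq:inside}. Since $W\ne A$ and $|N^-(W)|\le|I\cup C|\le\mu$, the choice of $A$ gives $|W|<L$.

Therefore $T^-$ is not contained in $R$, and so it contains an exit. This exit lies in $W\setminus R'$. By \eqref{eq:inside}, there is a vertex $q\in W\cap N^+(R')$. Apply $(\ast)$ to $q$ and the set $N^+(X)\setminus I\subseteq C$. Since $I\cap Z=\emptyset$, we obtain an in-tree with root $q$ and $L$ vertices that avoids $N^+(X)$. It is contained in $W$, which contradicts $|W|<L$.
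\end{proof}

From now on, $(R,Z)$, $D^+$, and $D^-$ are as in Lemma~\ref{lem:zone}. We use only the statement of that lemma, which is symmetric. So everything that we prove for $D^+$ also holds for $D^-$.

\section{Crossbars and wings}\label{sec:wings}

\paragraph{Crossbars.}
A \emph{crossbar} consists of pairwise disjoint sets $A_1,\dots,A_t,B_1,\dots,B_t\subseteq V(D)$, its \emph{parts}, with \emph{roots} $a_i\in A_i$ and $b_j\in B_j$, such that for all $i,j\in[t]$
\begin{itemize}
\item $a_i$ reaches every vertex of $A_i$ within $D[A_i]$,
\item every vertex of $B_j$ reaches $b_j$ within $D[B_j]$, and
\item $D$ has an edge from $A_i$ to $B_j$.
\end{itemize}
Its \emph{interior} is the set of its vertices other than the roots.

\paragraph{Wings.}
A \emph{wing} is an out-tree in $D^+$ or $D^-$ with at least $\ell$ vertices and depth at most $h$. A crossbar is \emph{winged} if it has at most $\mu/2$ vertices, its interior lies in $R$, and each $a_i$ is the root of a wing in $D^-$ and each $b_j$ is the root of a wing in $D^+$ so that the following holds: the $2t$ sets formed by a part together with its wing are pairwise disjoint. A wing is allowed to meet its own part.

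\begin{lemma}\label{lem:winged}
There is no winged crossbar.
\end{lemma}

\begin{proof}
Suppose there is one. We first separate each wing from its own part. Consider $B_j$ and its wing. Assign each vertex of the wing to its nearest ancestor in $B_j$, where a vertex counts as its own ancestor. This splits the wing into at most $\mu$ subtrees. One of them has at least $\ell/\mu=L$ vertices; let $b$ be its root. Add to $B_j$ the path of the wing from $b_j$ to $b$, and make $b$ the root of this part. The subtree meets the enlarged part only in $b$. The vertices of the added path other than $b$ lie in $R$.

Do the same for all parts, using $D^-$ for the parts $A_i$. We obtain a crossbar whose interior $I$ lies in $R$ and satisfies $|I|\le\mu/2+2th\le\mu-t$. Its roots are the roots of pairwise disjoint out-trees in $D^+$ and $D^-$, respectively. Each of these trees has at least $L$ vertices and avoids $I$.

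A set $C$ with $|C|<t$ misses one of the $t$ trees in $D^+$ and one of the $t$ trees in $D^-$. By (Z2), $C$ does not separate $\{b_1,\dots,b_t\}$ from $\{a_1,\dots,a_t\}$ in $D-I$. By Menger's theorem, $D-I$ has disjoint paths $P_1,\dots,P_t$, where $P_j$ runs from $b_j$ to $a_{\pi(j)}$ for some permutation $\pi$.

Take as the $j$th branch set a spanning in-tree of $B_j\cup P_j$ together with a spanning out-tree of $A_{\pi(j)}$, both rooted at $a_{\pi(j)}$. This is a model of $\K{t}$, a contradiction.
\end{proof}

\paragraph{Targets.}
A \emph{target} is an in-tree $U\subseteq D^+$ of depth at most $2h$, together with a wing in $D^+$ that has at most $2\ell$ vertices, has the same root as $U$, and is otherwise disjoint from $U$. The in-tree itself may be very large. Targets are \emph{disjoint} if they have no common vertex, wings included.

The next lemma says that $t$ disjoint targets cannot all be reached in a robust way.

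\begin{lemma}\label{lem:targets}
Let $U_1,\dots,U_t$ be the in-trees of pairwise disjoint targets. Then there is a set $S$ with $|S|\le w$ such that no vertex $y\in R$ satisfies both of the following.
\begin{enumerate}
\item[\textup{(i)}] $|B_{D^--S}(y,g)|\ge H$.
\item[\textup{(ii)}] For each $j\in[t]$ there is a path in $D^+$ of length at most $h$ from $y$ to $U_j$ that avoids $S$, except possibly for its last vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose not. We construct pairwise disjoint sets $\Phi_1,\dots,\Phi_{h^4}$, each with at most $2\ell$ vertices. To construct $\Phi_m$, let $S$ consist of the wings of the targets and the sets $\Phi_1,\dots,\Phi_{m-1}$. Then $|S|\le w$, so there is a vertex $y_m$ satisfying (i) and (ii). Let $P_{m1},\dots,P_{mt}$ be the paths given by (ii). Let $\Psi_m$ consist of $y_m$ and all vertices of each $P_{mj}$ other than its last one. Let $\Phi_m$ be the union of $\Psi_m$ and a wing in $D^--S$ with root $y_m$ and exactly $\ell$ vertices.

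Let $Q_{mj}$ be the path in $U_j$ from the last vertex of $P_{mj}$ to the root. It has at most $3h$ vertices. Call a vertex of $U_j$ \emph{heavy} if it lies on $Q_{mj}$ for at least $h^2$ indices $m$, and let $B_j$ be the set of heavy vertices of $U_j$. Then $B_j$ spans a subtree of $U_j$ containing the root, and $|B_j|\le3h^3$. Let $\Lambda_m$ be the set of non-heavy vertices of $Q_{m1},\dots,Q_{mt}$.

Discard each index $m$ for which $\Phi_m$ contains a heavy vertex. At most $3th^3\le h^4/2$ indices are discarded. Say that $m$ \emph{conflicts with} $m'\ne m$ if $\Lambda_m$ meets $\Phi_{m'}\cup\Lambda_{m'}$. A vertex of $\Lambda_m$ lies in fewer than $h^2$ sets $\Lambda_{m'}$ and in at most one set $\Phi_{m'}$. So each index conflicts with at most $3th^3$ others. Hence there are at least $h^4/(2(6th^3+1))\ge t$ remaining indices with no conflict among them.

For $t$ such indices $m$, take the parts $\Psi_m\cup\Lambda_m$ with roots $y_m$. Following $P_{mj}$ and then $Q_{mj}$ up to its first heavy vertex, we find an edge from $\Psi_m\cup\Lambda_m$ to $B_j$. So these parts and $B_1,\dots,B_t$ form a crossbar. Its interior lies in $R$, and it has at most $3th^3+4t^2h\le\mu/2$ vertices. With the wings chosen above and the wings of the targets it is winged, contrary to Lemma~\ref{lem:winged}.
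\end{proof}

\section{Balls keep growing}\label{sec:stall}

We say that a set $F$ \emph{blocks} a vertex $y\in R$ if $|B_{D^+-F}(y,h)|<N$. In particular, $F$ blocks all vertices of $F\cap R$.

\begin{lemma}\label{lem:stall}
Every set $C$ with $|C|\le hw$ blocks at most $x$ vertices of $R$.
\end{lemma}

\begin{proof}
Write $B_S(v,r)$ for $B_{D^+-S}(v,r)$. Suppose that the lemma fails for $C$. By (Z1), $C$ blocks a vertex $y$ with $|B_C(y,g)|\ge H$. Since $B_C(y,h)$ is finite, $B_C(y,h-1)$ contains no exit, and so it lies in $R$.

\paragraph{Finding a stable ball.}
Put $\varepsilon=1/(4t)$, $m=\lceil4t\ln N\rceil$, and $w_1=\ell h^{2t+1}$. For $0\le n\le m$, let $r_n=h-1-ng$. By \eqref{eq:large} we have $r_n\ge2g$. Call a pair $(v,S)$ \emph{$n$-admissible} if
\[
|S|\le hw+nw_1,\qquad |B_S(v,g)|\ge H,\qquad B_S(v,r_n)\subseteq R,\qquad |B_S(v,r_n)|<(1-\varepsilon)^nN .
\]
The pair $(y,C)$ is $0$-admissible. No pair is $m$-admissible, since $(1-\varepsilon)^mN\le1$. Choose $n$ maximum such that an $n$-admissible pair $(v,S)$ exists, and put $\Omega=B_S(v,r_n)$. Then $|\Omega|\ge H$.

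Let $S'\supseteq S$ with $|S'\setminus S|\le w_1$. Then $|S'|\le hw+hw_1\le h^\gamma/2$, so (Z1) applies to $S'$. For $u\in B_S(v,g)$ we have $B_{S'}(u,r_{n+1})\subseteq\Omega$. The maximality of $n$ therefore gives
\begin{equation}\label{eq:stable}
u\in B_S(v,g),\quad |B_{S'}(u,g)|\ge H\quad\Longrightarrow\quad |B_{S'}(u,r_{n+1})|\ge(1-\varepsilon)|\Omega| .
\end{equation}

We now build a winged crossbar. Throughout, $S'$ denotes the current set of used vertices, and initially $S'=S$. We check below that $|S'\setminus S|\le w_1$ at all times.

\paragraph{The roots $a_i$.}
For $i=1,\dots,t$ proceed as follows. Since $|B_S(v,g)|\ge H>2x$, property (Z1) gives a vertex $a_i\in B_S(v,g)$ whose balls of radius $g$ in $D^+-S'$ and in $D^--S'$ both have at least $H$ vertices. Choose a wing in $D^--S'$ with root $a_i$ and exactly $\ell$ vertices. By \eqref{eq:stable}, $D^+-S'$ contains an out-tree $T_i\subseteq\Omega$ with root $a_i$, depth less than $h$, and at least $(1-\varepsilon)|\Omega|$ vertices.

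Put $\theta_i=1/(\ell h^{2(t-i)+1})$. Let $X_i$ be the set of vertices with more than $\theta_i|\Omega|$ descendants in $T_i$, where a vertex counts as its own descendant. Then $X_i$ spans a subtree containing $a_i$. Each level of $T_i$ contains at most $1/\theta_i$ vertices of $X_i$, so $|X_i|\le\ell h^{2(t-i)+2}$. Add $X_i$ and the wing to $S'$.

Later we add to $S'$ only the $t$ parts $B_j$ and their wings, with at most $2\ell$ vertices for each $j$. So $|S'\setminus S|\le2\ell h^{2t}+3t\ell\le w_1$ throughout. The tree $T_i$ avoids everything used before it was chosen. Hence the number of vertices of $T_i\setminus X_i$ that ever belong to $S'$ is at most
\[
3t\ell+\sum_{k>i}|X_k|\le(3t+2)\,\ell h^{2(t-i)}\le\frac{1}{4t\theta_i}.
\]
Each of these vertices has at most $\theta_i|\Omega|$ descendants. So at all times, at most $|\Omega|/(4t)$ vertices of $T_i$ are descendants of a vertex of $(T_i\setminus X_i)\cap S'$.

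\paragraph{The parts $B_j$.}
For $j=1,\dots,t$ choose a vertex $b_j\in\Omega$ such that
\begin{itemize}
\item $b_j$ lies in all of $T_1,\dots,T_t$,
\item for each $i$, the path $P_{ij}$ of $T_i$ from $a_i$ to $b_j$ meets $S'$ only in $X_i$, and
\item $|B_{S'}(b_j,g)|\ge H$.
\end{itemize}
These conditions exclude at most $|\Omega|/4$, $|\Omega|/4$, and $x$ vertices, respectively, so $b_j$ exists. The last condition implies $b_j\notin S'$. Thus each $P_{ij}$ consists of a non-empty initial segment in $X_i$ followed by a non-empty terminal segment outside $S'$.

Let $B_j$ be the union of these $t$ terminal segments. Choose a wing in $D^+-S'$ with root $b_j$ and exactly $\ell$ vertices. Add $B_j$ and the wing to $S'$.

Finally, let $A_i$ be the union of the sets $P_{ij}\cap X_i$ over $j\in[t]$. The sets $A_i$ and $B_j$ form a crossbar in $R$ with at most $t^2h\le\mu/2$ vertices. Each part, with its wing, avoids all parts and wings chosen before it. So the crossbar is winged, contrary to Lemma~\ref{lem:winged}.
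\end{proof}

\section{Small sets trap few vertices}\label{sec:traps}

Lemma~\ref{lem:stall} allows the deletion of at most $hw$ vertices. In this section we treat the much larger sets that appear in the definition of an $H$-expanding zone.

\begin{lemma}\label{lem:trap}
Let $s$ be an integer with $H\le s\le H^\gamma$, and let $|S|\le s$. Then fewer than $s^c$ vertices $y\in R$ satisfy $|B_{D^+-S}(y,h)|<H^\nu$.
\end{lemma}

Suppose for a contradiction that $\Pi_0$ is a set of exactly $s^c$ such vertices. We may assume $S\subseteq V(D^+)$. Put
\[
Y=S\cup\bigcup_{y\in\Pi_0}B_{D^+-S}(y,h).
\]
Then $|Y|\le s+s^cH^\nu\le H^{2\nu}$. We keep this notation throughout the section, and construct $t$ targets that contradict Lemma~\ref{lem:targets}.

\subsection{Blocking with few small targets}

\begin{lemma}\label{lem:few}
Let $F$ be any set of vertices and let $\Pi\subseteq\Pi_0$. Then $D^+-F$ contains fewer than $t$ pairwise disjoint targets, whose in-trees have at most $s^{t+2}$ vertices each, such that the union of $F$ and these in-trees blocks at least $|\Pi|/s^t$ vertices of $\Pi$.
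\end{lemma}

\begin{proof}
Put $G=D^+-F$, and let $S_1$ be the set of vertices $z\in S$ with $|B_G(z,h)|\ge N/(2s)$. An \emph{$S$-path} is a path in $G$ of length at most $h$ that starts in $\Pi$, ends in $S_1$, and has no other vertex in $S$. Every $S$-path lies in $Y$.

Let $y\in\Pi$, and suppose that $F'\supseteq F$ meets every $S$-path starting in $y$. Then
\[
B_{D^+-F'}(y,h)\subseteq B_{D^+-S}(y,h)\cup\bigcup_{z\in S\setminus S_1}B_G(z,h).
\]
The right-hand side has fewer than $H^\nu+N/2\le N$ vertices. So $F'$ blocks $y$.

\paragraph{Choosing wings.}
For each $z\in S_1$, fix an out-tree $T_z\subseteq G$ with root $z$, depth at most $h$, and $\lceil N/(2s)\rceil$ vertices. We cut disjoint \emph{bunches} off $T_z$. While more than $\ell$ vertices remain, take a deepest vertex $r$ with at least $\ell$ remaining proper descendants. The remaining subtree at each child of $r$ has at most $\ell$ vertices. Remove some of these subtrees, with between $\ell$ and $2\ell-1$ vertices in total. They form a bunch, and $r$ is its \emph{base}. We obtain at least $N/(5s\ell)$ bunches. Each of them forms a wing together with its base.

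For each $z\in S_1$, choose one of its bunches independently and uniformly at random. Let $Q_z$ be the path of $T_z$ from $z$ to the base of the chosen bunch. It avoids that bunch.

Fix $z$ and the choices for all other vertices of $S_1$. The set $Y$ and the other bunches and paths have at most $2H^{2\nu}$ vertices in total. So the bunch of $z$ meets one of them with probability at most $10s\ell H^{2\nu}/N$. Since $10s^2\ell H^{2\nu}<N$, we can make the choices so that the chosen bunches are pairwise disjoint and avoid
\[
Y'=Y\cup\bigcup_{z\in S_1}Q_z .
\]

Let $G'$ be the subgraph of $G$ induced by $Y'\setminus F$. Consider the vertices that reach one of the chosen bases by a path of length at most $2h$ in $G'$. A shortest-path forest partitions them into at most $s$ in-trees of depth at most $2h$, rooted at the bases. We call these in-trees \emph{classes}. Attaching to each root one of the chosen bunches based there turns the classes into pairwise disjoint targets. The set $S_1$ and all $S$-paths lie in the union of the classes.

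\paragraph{Forks.}
A \emph{fork} consists of a vertex $y\in\Pi$, its \emph{centre}, and $t$ initial segments of $S$-paths starting in $y$ that end in $t$ different classes. Its \emph{body} consists of $y$ and all vertices of each segment other than its last one. A body has at most $th$ vertices. Take a maximal family of forks with pairwise disjoint bodies.

Suppose that this family has more than $s^t(w+x)$ members. Then more than $w+x$ of them end in the same $t$ classes. Let $S'$ be any set of at most $w$ vertices. It meets at most $w$ of their bodies. By (Z1), at most $x$ of their centres violate condition (i) of Lemma~\ref{lem:targets} for $S'$. So some centre satisfies (i) and (ii) for $S'$ and these $t$ classes. This contradicts Lemma~\ref{lem:targets}.

Hence the union $W$ of the bodies has at most $s^t(w+x)th\le s^{t+1}$ vertices. In each class, keep only the root and the paths from the vertices of $W\cup S_1$ to the root. The resulting \emph{pruned classes} have at most $(s^{t+1}+s)(2h+1)\le s^{t+2}$ vertices each.

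We claim that every $y\in\Pi$ is blocked by the union of $F$ and fewer than $t$ pruned classes. If $y\in W$, then the pruned class containing $y$ suffices. Otherwise, stop each $S$-path starting in $y$ at its first vertex in $W\cup S_1$. By the maximality of our family, these initial segments end in fewer than $t$ classes. The corresponding pruned classes meet all $S$-paths starting in $y$, which proves the claim.

There are at most $s^t$ sets of fewer than $t$ classes. One of them therefore works for at least $|\Pi|/s^t$ vertices of $\Pi$.
\end{proof}

\subsection{Stopping an in-tree in time}

For $\Pi\subseteq\Pi_0$, call the pair $(\Pi,F)$ \emph{$(p,q)$-robust} if, for every set $C$ with $|C|\le p$, the set $F\cup C$ blocks at most $q$ vertices of $\Pi$. This property is preserved when $\Pi$ is replaced by a subset. Put $\kappa=s^{4t^2}$.

\begin{lemma}\label{lem:peel}
Let $(\Pi,F)$ be $(p,q)$-robust, where $\Pi\ne\emptyset$ and $p>w$. Put $p'=p-w-1$, and let $U$ be a finite in-tree in $D^+-F$. Then there is a set $\Pi'\subseteq\Pi$ for which one of the following holds.
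\begin{enumerate}
\item[\textup{(a)}] $|\Pi'|\ge|\Pi|/2$, and $(\Pi',F\cup U)$ is $(p',\kappa q)$-robust.
\item[\textup{(b)}] $|\Pi'|\ge|\Pi|/(2|U|)$, and $U$ has a subtree $U'$ containing the root such that $(\Pi',F\cup U')$ is $(p',\kappa q)$-robust. Moreover, for every set $S'$ with $|S'|\le w$, all but at most $|\Pi'|/\kappa$ vertices of $\Pi'$ have a path of length at most $h$ to $U'$ in $D^+-S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
List the vertices of $U$ as $u_1,\dots,u_m$ in order of non-decreasing distance to the root, and put $U_j=\{u_1,\dots,u_j\}$. We remove vertices from $\Pi$ in stages $j=1,\dots,m$. In stage $j$ we repeat the following for as long as possible. Choose a set $C$ with $|C|\le p'$ such that $F\cup U_j\cup C$ blocks more than $\kappa q$ of the remaining vertices. Remove these vertices, and call them a \emph{group} with \emph{witness} $C$.

After stage $j$, the set of remaining vertices forms a $(p',\kappa q)$-robust pair with $F\cup U_j$. By assumption, this also holds for $j=0$, with $U_0=\emptyset$. If at least half of $\Pi$ remains after stage $m$, then (a) holds.

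Otherwise, for some $j$, the set $\Pi'$ of vertices removed in stage $j$ has at least $|\Pi|/(2m)$ elements. Put $U'=U_{j-1}$. The vertices of $\Pi'$ still remained after stage $j-1$, so $(\Pi',F\cup U')$ is $(p',\kappa q)$-robust.

Let $|S'|\le w$, and consider a group of stage $j$ with witness $C$. Put $F'=F\cup C\cup S'\cup\{u_j\}$. Since $|C\cup S'\cup\{u_j\}|\le p$, the set $F'$ blocks at most $q$ vertices of the group. This is less than a $1/\kappa$ fraction of the group. Every other vertex $y$ of the group is blocked by $F'\cup U'$ but not by $F'$. So $B_{D^+-F'}(y,h)$ meets $U'$, which gives the required path.

In particular $U'$ is non-empty, so it spans a subtree containing the root. Summing over the groups of stage $j$ gives (b).
\end{proof}

\subsection{Finding $t$ targets}

\begin{proof}[Proof of Lemma~\ref{lem:trap}]
We maintain a $(p,q)$-robust pair $(\Pi,F)$. Initially $(\Pi,F)=(\Pi_0,\emptyset)$, which is $(hw,x)$-robust by Lemma~\ref{lem:stall}. We perform $t$ rounds, each consisting of three steps.
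\begin{enumerate}
\item Apply Lemma~\ref{lem:few} to obtain fewer than $t$ disjoint targets in $D^+-F$. Replace $\Pi$ by the set of those of its vertices that are blocked by the union of $F$ and their in-trees.
\item Apply Lemma~\ref{lem:peel} to these in-trees, one after another, until outcome (b) occurs. After each application, replace $\Pi$, $F$, $p$, and $q$ as that lemma indicates.
\item Outcome (b) gives a subtree $U'$. It forms a target together with the wing at its root. Record this target, add its wing to $F$, and decrease $p$ by $2\ell$.
\end{enumerate}

We check that the rounds can be carried out. Lemma~\ref{lem:peel} is applied at most $t^2$ times in total. Hence at all times
\[
p\ge hw-t^2(w+1)-2t\ell>w\qquad\text{and}\qquad q\le x\kappa^{t^2}\le s^{4t^4+1}.
\]
In one round, $|\Pi|$ decreases by a factor of at most $s^t\cdot2^t\cdot s^{t+2}\le s^{2t+3}$. As $t(2t+3)\le4t^2-1$ and $c=6t^4$, at all times
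\[
|\Pi|\ge s^{c-4t^2+1}>q .
\]
It follows that outcome (b) occurs in every round. Otherwise, at the end of the second step, $F$ would contain all the in-trees and would block all of $\Pi$. This is impossible for a $(p,q)$-robust pair with $|\Pi|>q$.

Each recorded target is contained in $F$ from the end of its round onwards, and later targets avoid $F$. So the $t$ recorded targets are pairwise disjoint.

Let $\Pi$ be the final set, and let $S'$ be any set of at most $w$ vertices. By outcome (b), at most $t|\Pi_0|/\kappa=ts^{c-4t^2}$ vertices of $\Pi$ violate condition (ii) of Lemma~\ref{lem:targets} for $S'$ and the recorded targets. By (Z1), at most $x$ vertices violate condition (i). Since
\[
ts^{c-4t^2}+x<s^{c-4t^2+1}\le|\Pi|,
\]
some vertex of $\Pi$ satisfies both conditions. This contradicts Lemma~\ref{lem:targets}.
\end{proof}

\section{Proof of the expansion theorem}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
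We show that the zone $(R,Z)$ of Lemma~\ref{lem:zone} is $H$-expanding, where $H=h^\nu$. We know that $|Z|\le H$. Lemmas~\ref{lem:stall} and~\ref{lem:trap} hold for $D^+$ and, by symmetry, for $D^-$.

Let $G\in\{D^+,D^-\}$ have no exits. Since $|R|>x$, Lemma~\ref{lem:stall} with $C=\emptyset$ gives a vertex $y\in R$ with $|B_G(y,h)|\ge N$. This ball lies in $R$, so $|R|\ge N\ge H^\nu$.

Finally, $h\le\sqrt H$. So Lemma~\ref{lem:trap} gives the required lower bound on balls of radius $\sqrt H$, in both digraphs and for every integer $s$ with $H\le s\le H^\gamma$.
\end{proof}

\begin{thebibliography}{ACH+19}

\bibitem[ACH+19]{ACHLMT}
P.~Aboulker, N.~Cohen, F.~Havet, W.~Lochet, P.~F.~S. Moura, and S.~Thomass\'e.
Subdivisions in digraphs of large out-degree or large dichromatic number.
\emph{Electron. J. Combin.}, 26(3):P3.19, 2019.

\bibitem[AKKW16]{AKKW}
S.~Akhoondian Amiri, K.~Kawarabayashi, S.~Kreutzer, and P.~Wollan.
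The Erd\H{o}s--P\'osa property for directed graphs.
arXiv:1603.02504, 2016.

\bibitem[CIL+26]{CILNS}
V.~Campos, A.~Ibiapina, R.~Lopes, R.~Nogueira, and I.~Sau.
Toward a human-friendly proof of a polynomial bound for the Directed Grid Theorem.
arXiv:2611.34710, 2026.

\bibitem[GPS19]{GPS}
A.~Gir\~ao, K.~Popielarz, and R.~Snyder.
Subdivisions of digraphs in tournaments.
arXiv:1908.03733, 2019.

\bibitem[Ham77]{Ham77}
Y.~O. Hamidoune.
Sur les atomes d'un graphe orient\'e.
\emph{C. R. Acad. Sci. Paris S\'er. A}, 284:1253--1256, 1977.

\bibitem[HKKW26]{HKKW}
M.~Hatzel, K.~Kawarabayashi, S.~Kreutzer, and S.~Wiederrecht.
A directed flat wall theorem excluding a crossrow grid.
arXiv:2608.02997, 2026.

\bibitem[HKP+24]{HKPRSW}
M.~Hatzel, S.~Kreutzer, E.~Protopapas, F.~Reich, G.~Stamoulis, and S.~Wiederrecht.
Generating strongly $2$-connected digraphs.
arXiv:2411.09791, 2024.

\bibitem[KK15]{KK15}
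K.~Kawarabayashi and S.~Kreutzer.
The directed grid theorem.
In \emph{Proc. STOC 2015}, pages 655--664, 2015.

\bibitem[KOY08]{KOY}
D.~K\"uhn, D.~Osthus, and A.~Young.
A note on complete subdivisions in digraphs of large outdegree.
\emph{J. Graph Theory}, 57:1--6, 2008.

\bibitem[KS96]{KS96}
J.~Koml\'os and E.~Szemer\'edi.
Topological cliques in graphs II.
\emph{Combin. Probab. Comput.}, 5:79--90, 1996.

\bibitem[Mad67]{Mader67}
W.~Mader.
Homomorphieeigenschaften und mittlere Kantendichte von Graphen.
\emph{Math. Ann.}, 174:265--268, 1967.

\bibitem[Mad85]{Mader85}
W.~Mader.
Degree and local connectivity in digraphs.
\emph{Combinatorica}, 5:161--165, 1985.

\bibitem[PRS94]{PRS}
S.~Plotkin, S.~Rao, and W.~D. Smith.
Shallow excluded minors and improved graph decompositions.
In \emph{Proc. SODA 1994}, pages 462--470, 1994.

\bibitem[ST87]{ST87}
P.~Seymour and C.~Thomassen.
Characterization of even directed graphs.
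\emph{J. Combin. Theory Ser. B}, 42:36--45, 1987.

\bibitem[Tho85]{Tho85}
C.~Thomassen.
Even cycles in directed graphs.
\emph{European J. Combin.}, 6:85--89, 1985.

\bibitem[Tho91]{Tho91}
C.~Thomassen.
Highly connected non-$2$-linked digraphs.
\emph{Combinatorica}, 11:393--395, 1991.

\bibitem[Tho92]{Tho92}
C.~Thomassen.
The even cycle problem for directed graphs.
\emph{J. Amer. Math. Soc.}, 5:217--229, 1992.

\bibitem[Wie20]{Wie20}
S.~Wiederrecht.
Digraphs of directed treewidth one.
\emph{Discrete Math.}, 343(12):112124, 2020.

\end{thebibliography}

\end{document}
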